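\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Eh}{\mathbb{E}^{h}}
\newcommand{\EST}{\mathbb{E}^{\mathrm{ST}}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\qh}{\widehat{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sumstar}{\sideset{}{^*}\sum}

\title[Simple central zeroes beyond seven eighths]{On simple central zeroes of modular $L$-functions: beyond seven eighths}
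\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kowalski, Michel and VanderKam showed in 2000 that asymptotically at least $7/8$ of the odd newforms of weight $2$ and prime level $q$ have analytic rank one. We raise this proportion to $88.2\%$ for every large prime $q$. It follows that the Mordell--Weil rank of $J_0(q)$ exceeds $0.441$ times its dimension. We do not lengthen the mollifier. Instead we show that the Cauchy--Schwarz inequality is not sharp, by computing the correlation of the mollified central derivative with the square of a sum over primes. This computation uses the recently established zero-free half-plane for Dirichlet $L$-functions. Nothing is assumed about the zeroes of modular $L$-functions.
\end{abstract}

\maketitle

\section{Introduction}

In a natural family of $L$-functions, almost every member is expected to vanish at the central point to the least order that its functional equation allows. The main tool for proving results in this direction is the method of mollifiers. The proportion that it yields depends on the length of the mollifier, and in several classical families the admissible length has reached a natural barrier. In this paper we improve the proportion in one such family while staying behind the barrier.

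Let $q$ be a prime and let $\HH$ be the set of normalized newforms of weight $2$ for $\Gamma_0(q)$. For $f\in\HH$ we write $L(s,f)=\sum_n\lambda_f(n)n^{-s}$, with central point $s=1/2$. We call $f$ even or odd according as its root number $w_f$ is $1$ or $-1$. Asymptotically half of the forms are odd, and for these $L(1/2,f)=0$. Brumer~\cite{Brumer} and Murty~\cite{Murty} conjectured that the exceptional set
\[
\VV:=\{f\in\HH\colon w_f=-1,\ L'(1/2,f)=0\}
\]
has size $o(|\HH|)$.

To bound $|\VV|$, one chooses a linear form $M(f)=\sum_{m\leq q^{\theta/2}}x_m\lambda_f(m)$ for which $U(f)=L'(1/2,f)M(f)$ is usually close to $1$. Writing $\E^-$ for an average over the odd forms, one has
\begin{equation}\label{eq:classical}
\E^-\mathbf{1}_{\VV}\leq \E^-(1-U)^2.
\end{equation}
After the best rescaling of $M$, this is the familiar application of the Cauchy--Schwarz inequality to the first two mollified moments.

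Duke~\cite{Duke} studied non-vanishing in this family by means of unmollified moments. Positive proportions were then obtained by VanderKam~\cite{VanderKam} and by Kowalski and Michel~\cite{KM}, the latter showing that at least $19/27-o(1)$ of the odd forms lie outside $\VV$. Kowalski, Michel and VanderKam~\cite{KMV} could take any $\theta<1$, which is also the range in the work of Iwaniec and Sarnak~\cite{IS} on even forms. Their mollifier makes the right-hand side of~\eqref{eq:classical} equal to $(1+\theta)^{-3}+o(1)$, and so gives the proportion $7/8-o(1)$. The same constant occurs in Soundararajan's theorem~\cite{Sound} on quadratic Dirichlet $L$-functions. As far as we know, $7/8$ has remained the best proportion in the literature for our family. Under the Generalized Riemann Hypothesis, including that for the functions $L(s,f)$, Iwaniec, Luo and Sarnak~\cite{ILS} obtained $15/16$.

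We use one input that was not available to these authors, namely the quasi-Riemann hypothesis for Dirichlet $L$-functions:
\begin{equation}\label{eq:QRH}\tag{QRH}
\text{there is a $\Theta<1$ such that no Dirichlet $L$-function vanishes for $\re(s)>\Theta$.}
\end{equation}
Here $\zeta(s)$ is included. This statement is proved with $\Theta=7/8$ in the recent preprint~\cite{OpenAI}. Any $\Theta<1$ suffices for us, and our constants do not depend on it. We keep~\eqref{eq:QRH} in the statements to make the dependence visible. With~\cite{OpenAI} they are unconditional.

\begin{theorem}\label{thm:main}
Assume~\eqref{eq:QRH}. For every sufficiently large prime $q$,
\[
|\{f\in\HH\colon w_f=-1,\ L'(1/2,f)\neq0\}|>0.882\,|\{f\in\HH\colon w_f=-1\}|.
\]
Moreover, the left-hand side exceeds $0.441\,|\HH|$.
\end{theorem}

The Jacobian $J_0(q)$ of $X_0(q)$ has dimension $|\HH|$. By the work of Gross and Zagier~\cite{GZ}, its rank over $\mathbb{Q}$ is at least the number of $f\in\HH$ for which $L(s,f)$ has a simple central zero (see~\cite[Section 1]{KM}). We therefore improve the constant $7/16=0.4375$ that follows from~\cite{KMV}.

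\begin{corollary}
Assume~\eqref{eq:QRH}. For every sufficiently large prime $q$,
\[
\operatorname{rank}J_0(q)(\mathbb{Q})>0.441\dim J_0(q).
\]
\end{corollary}

The source of the gain is easy to describe. Let $U$ be the mollified derivative of~\cite{KMV} with $\theta$ close to $1$, and let
\[
Y(f)=\sum_{p\leq q^{\theta/2}}\frac{\lambda_f(p)}{\sqrt p}\cdot\frac{\log p}{\log \sqrt q}.
\]
After smoothing, and in the limit $\theta\to1$, our moment calculations give
\begin{equation}\label{eq:pseudo}
\E^-(1-U)=\frac18,\qquad \E^-(1-U)Y=-\frac18\cdot\frac{11}{8},\qquad \E^-(1-U)Y^2=\frac18\cdot\frac{23}{20}.
\end{equation}
If~\eqref{eq:classical} were sharp, then $1-U$ would be essentially $\mathbf{1}_\VV$. The variance of $Y$ on $\VV$ would then be $\frac{23}{20}-(\frac{11}{8})^2$, which is negative. Theorem~\ref{thm:main} is a quantitative form of this contradiction.

The main work lies in the last formula of~\eqref{eq:pseudo}. It is a first moment of $L'(1/2,f)$ twisted by $MY^2$, which has length almost $q^{3/2}$. The asymptotic formula for individual twists (see Bettin~\cite{Bettin}) covers only lengths below $q$. As in~\cite{ILS}, we expand the Kloosterman sums in Dirichlet characters. In place of the Riemann hypothesis we then use~\eqref{eq:QRH}, a zero density estimate and the large sieve.

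\begin{remark}
The closest earlier argument known to us is that of Xu~\cite{Xu} on simple zeroes of $\zeta(s)$. Xu inserts a prime sum of known sign into a least squares inequality like~\eqref{eq:classical}, and uses fourth moments as well as mixed moments with long products of prime sums. There the sign comes from the Riemann hypothesis for the function under study. This is not available for $L(s,f)$, and our extra term is non-negative because it is a square.
\end{remark}

Section~\ref{sec:general} contains the elementary inequality that replaces~\eqref{eq:classical}. In Section~\ref{sec:reduction} we state three moment estimates and deduce Theorem~\ref{thm:main} from them. Section~\ref{sec:aux} collects auxiliary results. The two routine moment estimates are proved in Section~\ref{sec:routine}, and the long first moment in Section~\ref{sec:long}.

\section{A general inequality}\label{sec:general}

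\begin{lemma}\label{le:general}
Let $\E$ denote a sum with non-negative weights over a finite set, and let $\VV$ be a subset. Let $U$ and $S$ be real functions such that $U=0$ on $\VV$ and $S\geq0$. Then, for every $\kappa\geq0$,
\begin{equation}\label{eq:general}
\E\mathbf{1}_\VV\leq\E(1+\kappa S-U)^2.
\end{equation}
The right-hand side is smaller than $\E(1-U)^2$ for some $\kappa\geq 0$ if and only if $\E(1-U)S<0$.
\end{lemma}

\begin{proof}
On $\VV$ we have $1+\kappa S-U\geq1$. The second claim follows by expanding the square.
\end{proof}

The second claim is a one-sided version of the orthogonality test that decides whether an extra piece improves a mollifier, for which see \v Cech and Matom\"aki~\cite[Section 2]{CM}. We shall take $S=(Y+\frac65)^2$. For this choice,~\eqref{eq:pseudo} gives $\E^-(1-U)S=-\frac{71}{800}$.

\begin{remark}
Applying~\eqref{eq:general} to the odd forms alone would require the average of $w_fY^4$, which we do not evaluate. We therefore apply it to all of $\HH$. To reduce the contribution of the even forms, we include in $U$ some mollified derivatives of even order of the completed $L$-function. These vanish on all odd forms.
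\end{remark}

\section{Reducing Theorem~\ref{thm:main} to moment estimates}\label{sec:reduction}

From now on we assume~\eqref{eq:QRH}, and limits are taken as $q\to\infty$ through primes. We usually drop $f$ from the notation. Put $\qh=\sqrt q/(2\pi)$ and $\LL=\log\qh$. The functional equation reads
\[
\Lambda(\alpha):=\qh^{\,\alpha}\Gamma(1+\alpha)L(\tfrac12+\alpha,f)=w_f\Lambda(-\alpha),\qquad w_f=\sqrt q\,\lambda_f(q).
\]
We write $\Eh F=\sum_{f\in\HH}\omega_fF(f)$ for the harmonic average, where $\omega_f=1/(4\pi\langle f,f\rangle)$.

For $q\nmid mn$ we have the Hecke relation $\lambda(m)\lambda(n)=\sum_{d\mid(m,n)}\lambda(mn/d^2)$, so that $\lambda(n)$ is a polynomial in the $\lambda(p)$. Let $\EST$ be the expectation for which the $\lambda(p)$ are independent variables with the Sato--Tate distribution. Then $\EST\lambda(m)\lambda(n)=\mathbf{1}_{m=n}$. By a \emph{local weight} we mean a real polynomial $W$ in finitely many $\lambda(p)$ that does not depend on $q$, and we put $\overline W=\EST W$. Local weights serve only to pass from harmonic to natural averages, through the following lemma.

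\begin{lemma}\label{le:weights}
Let $r_f=1/(|\HH|\omega_f)$. For every $\eta>0$ there is a local weight $W$, non-negative on $\HH$ for all large $q$, such that $\limsup\Eh|r_f-W|\leq\eta$.
\end{lemma}

Call a smooth function $P\colon[0,\infty)\to\mathbb{R}$ \emph{admissible} if it vanishes on $[\theta,\infty)$ for some $\theta<1$. Let $\psi(m)=\prod_{p\mid m}(1+1/p)$. For an admissible $P$ and an integer $k\geq0$, define
\[
M_P=\frac{\LL}{\zeta(2)}\sum_m\frac{\mu(m)\lambda(m)}{\psi(m)\sqrt m}P\Big(\frac{\log m}{\LL}\Big),\qquad T_{k,P}=\LL^{-k}\Lambda^{(k)}(0)M_P.
\]
The functional equation shows that $T_{k,P}$ vanishes unless $w_f=(-1)^k$. To $T_{k,P}$ we attach the number and the function
\[
m_{k,P}=kP(0)-P'(0),\qquad c_{k,P}(a,z)=z^kP''(a)-k(k-1)z^{k-2}P(a).
\]
Here $(a,z)$ lies in $\Omega=[0,1]\times[-1,1]$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\Omega)$.

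For a real smooth function $h$ with compact support in $(0,1)$, let
\[
Y=\frac1{\LL}\sum_p\frac{\lambda(p)\log p}{\sqrt p}h\Big(\frac{\log p}{\LL}\Big),\qquad v=\int_0^1sh(s)^2\,ds,
\]
and
\[
K_1(a,z)=h(a+1-z),\qquad K_2(a,z)=\int_a^{1-z}h(s)h(a+1-z-s)\,ds.
\]
The last integral is oriented. In the following propositions the local weight $W$, the function $h$, the admissible functions and the orders of the derivatives are all fixed.

\begin{proposition}\label{prop:Y}
For $j=0,1,2,3,4$, the average $\Eh WY^j$ tends to $\overline W$ times $1,0,v,0,3v^2$ respectively. For $j=0,1,2$ we have $\Eh w_fWY^j\to0$.
\end{proposition}

\begin{proposition}\label{prop:second}
We have
\[
\Eh WT_{k,P}T_{l,Q}\to\overline W\Big(\big(1+(-1)^{k+l}\big)m_{k,P}m_{l,Q}+\langle c_{k,P},c_{l,Q}\rangle\Big).
\]
\end{proposition}

\begin{proposition}\label{prop:long}
The following hold.
\begin{enumerate}[(i)]
\item $\Eh WT_{k,P}\to\overline W\,m_{k,P}$.
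\item $\Eh WT_{k,P}Y\to\overline W\,\langle c_{k,P},K_1\rangle$.
\item $\Eh WT_{k,P}Y^2\to\overline W\big(v\,m_{k,P}+\langle c_{k,P},K_2\rangle\big)$.
\end{enumerate}
\end{proposition}

Proposition~\ref{prop:second} is a bilinear version of the second moment computed in~\cite{KMV}. The new estimate is Proposition~\ref{prop:long}(iii).

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Lemma~\ref{le:weights} and Propositions~\ref{prop:Y}--\ref{prop:long}]
Let $T^+$ be a finite sum of functions $T_{k,Q}$ with $k$ even, and let $m^+$ and $c^+$ be the corresponding sums of the $m_{k,Q}$ and $c_{k,Q}$. For $\kappa\geq0$ and real $\nu,\xi$ put
\[
A=1+\kappa(Y+\nu)^2,\qquad U=T_{1,P}+T^++\xi(1+w_f).
\]
Then $U$ vanishes on $\VV$. Write
\[
A_0=1+\kappa(v+\nu^2),\qquad K=2\nu K_1+K_2,\qquad m=m_{1,P},\qquad c=c_{1,P}.
\]
The three propositions, and the parity of the $T_{k,P}$, give
\begin{align*}
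\Eh WA^2&\to\overline W\big(A_0^2+\kappa^2(4\nu^2v+2v^2)\big),\\
\Eh WAU&\to\overline W\big(A_0(m+m^++\xi)+\kappa\langle c+c^+,K\rangle\big),\\
\Eh WU^2&\to\overline W\big(2m^2+2(m^++\xi)^2+\|c\|^2+\|c^+\|^2\big).
\end{align*}
We choose $\xi=A_0/2-m^+$. With $g=P''$ we have $m=\int_0^1(1+a)g(a)\,da$ and $c=zg(a)$. Setting $\gamma(a)=\int_{-1}^1zK(a,z)\,dz$, we obtain $\Eh W(A-U)^2\to\overline W\mathcal{Q}$, where
\begin{equation}\label{eq:Q}
\begin{aligned}
\mathcal{Q}={}&\frac12\Big(A_0-2\int_0^1(1+a)g\Big)^2+\frac23\int_0^1g^2-2\kappa\int_0^1\gamma g\\
&+\kappa^2(4\nu^2v+2v^2)+\|c^+\|^2-2\kappa\langle c^+,K\rangle.
\end{aligned}
\end{equation}

Now take $W$ from Lemma~\ref{le:weights}. Since $\Eh r_f=1$, we have $\overline W\leq1+\eta$. By Lemma~\ref{le:general},
\[
\frac{|\VV|}{|\HH|}=\Eh r_f\mathbf{1}_\VV\leq\Eh W(A-U)^2+\eta+o(1)\leq(1+\eta)\mathcal{Q}+\eta+o(1).
\]
As $\eta$ is arbitrary,
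\begin{equation}\label{eq:VQ}
\limsup|\VV|/|\HH|\leq\mathcal{Q}.
\end{equation}
In the same way $\Eh w_fW\to0$ shows that $(\frac12+o(1))|\HH|$ of the forms are odd.

We next enlarge the set of permitted parameters. The functions $g=P''$ with $P$ admissible are dense in $L^2[0,1]$. By induction on even $k$, the closure of the set of possible $c^+$ contains $z^kL^2[0,1]$. Hence it contains every function in $L^2(\Omega)$ that is even in $z$. Finally, if $h$ tends boundedly and almost everywhere to $\mathbf{1}_{[0,1]}$, then $v$ converges, and $K$ converges in $L^2(\Omega)$. By the continuity of~\eqref{eq:Q}, the bound~\eqref{eq:VQ} thus holds for $h=\mathbf{1}_{[0,1]}$, any $g\in L^2[0,1]$ and any even $c^+\in L^2(\Omega)$.

Let $K^+$ be the even part of $K$ with respect to $z$. We take
\[
c^+=\kappa K^+,\qquad g(a)=\frac32\kappa\gamma(a)+\frac{3C}{16}(1+a),\qquad\text{where}\quad C=A_0-3\kappa\int_0^1(1+a)\gamma.
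\]
Since $\int_0^1(1+a)^2\,da=7/3$, the first bracket in~\eqref{eq:Q} equals $C/8$. Completing the square in $g$ gives
\begin{equation}\label{eq:Q2}
\mathcal{Q}=\frac{C^2}{16}+\kappa^2\Big(4\nu^2v+2v^2-\|K^+\|^2-\frac32\int_0^1\gamma^2\Big).
\end{equation}

For $h=\mathbf{1}_{[0,1]}$ we have $v=1/2$. Writing $x_+=\max(x,0)$, we have for $0<z<1$
\[
K(a,z)=2\nu\mathbf{1}_{z>a}+(1-a-z),\qquad K(a,-z)=(1-a-z)_+.
\]
It follows that $\gamma(a)=\nu(1-a^2)-a^2/2+a^3/6$, and so
\[
\int_0^1(1+a)\gamma=\frac{11}{12}\nu-\frac{13}{60},\qquad\int_0^1\gamma^2=\frac{8}{15}\nu^2-\frac{19}{180}\nu+\frac{11}{420}.
\]
Furthermore
\[
\|K^+\|^2=\frac12\int_0^1\!\!\int_0^1\big(2\nu\mathbf{1}_{z>a}+2(1-a-z)_+-(a+z-1)_+\big)^2\,da\,dz=\nu^2+\frac\nu6+\frac5{24}.
\]
Substituting into~\eqref{eq:Q2}, we find that
\[
2\mathcal{Q}=\frac18\Big(1+\kappa\Big(\nu^2-\frac{11}{4}\nu+\frac{23}{20}\Big)\Big)^2+\kappa^2\Big(\frac25\nu^2-\frac{\nu}{60}+\frac{53}{105}\Big).
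\]
The choice $\kappa=0$ recovers the value $1/8$ of~\cite{KMV}. For $\nu=6/5$ and $\kappa=2/25$ we get
\[
2\mathcal{Q}=\frac{(0.9432)^2}{8}+\frac{4}{625}\cdot\frac{5569}{5250}=0.117992\ldots<0.118.
\]
Together with~\eqref{eq:VQ}, this proves both assertions.
\end{proof}

The choice $h=\mathbf{1}_{[0,1]}$ was made to keep the integrals simple, and we do not claim that it is optimal.

\section{Auxiliary results}\label{sec:aux}

Below, $\eps>0$ is arbitrarily small, and in upper bounds we do not distinguish between $q^{\eps}$ and $q^{O(\eps)}$. The letter $E$ denotes an arbitrarily large constant. Implied constants may depend on $\eps$, $E$, $\Theta$ and all the fixed data.

\subsection{Consequences of the Petersson formula}
There are no oldforms of weight $2$ and prime level. Thus the Petersson formula~\cite[Chapter 14]{IK} reads
\[
\Eh\lambda(m)\lambda(n)=\mathbf{1}_{m=n}-2\pi\sum_{q\mid c}\frac{S(m,n;c)}{c}J_1\Big(\frac{4\pi\sqrt{mn}}{c}\Big).
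\]
We have $w_f\lambda(n)=\sqrt q\,\lambda(nq)$. For $q\nmid\ell$, the sum $S(\ell,nq;bq)$ equals $-S(\ell\overline q,n;b)$ if $q\nmid b$, and vanishes otherwise. Hence
\begin{equation}\label{eq:rootPet}
\Eh w_f\lambda(\ell)\lambda(n)=\frac1{\qh}\sum_{(b,q)=1}\frac{S(\ell\overline q,n;b)}{b}J_1\Big(\frac{2\sqrt{\ell n}}{\qh\, b}\Big)\qquad(q\nmid\ell).
\end{equation}
In particular, Weil's bound and $J_1(x)\ll x$ give
\begin{equation}\label{eq:rootbound}
\Eh w_f\lambda(\ell)\ll\sqrt\ell/q\qquad(q\nmid\ell).
\end{equation}

By a \emph{polynomial of length $N$} we mean a sum $\sum_{n\leq N,\,q\nmid n}g(n)\lambda(n)/\sqrt n$ with $g(n)\ll q^\eps$. By the Hecke relation, a product of polynomials of lengths $M,N\leq q^{O(1)}$ is a polynomial of length $MN$. The next lemma is a standard form of the large sieve for cusp forms (compare~\cite{DFI}).

\begin{lemma}\label{le:LS}
Let $G_1$ and $G_2$ be polynomials of lengths $M,N\leq q^2$. Then
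\[
\Eh G_1G_2=\EST G_1G_2+O\Big(q^{\eps}\frac{\sqrt{MN}}{q}\Big(1+\frac Mq\Big)^{1/2}\Big(1+\frac Nq\Big)^{1/2}\Big).
\]
\end{lemma}

\begin{proof}
The diagonal of the Petersson formula gives $\EST G_1G_2$. The moduli $c>q^{30}$ are negligible by Weil's bound. For the others we separate variables using the absolutely convergent integral
\[
J_1(2y)=\frac1{2\pi i}\int_{(1/2-\eps)}\frac{\Gamma(1/2-s)}{\Gamma(3/2+s)}y^{2s}\,ds.
\]
Opening the Kloosterman sum and using the Cauchy--Schwarz inequality, we have
\[
\Big|\sum_{m\leq M}\sum_{n\leq N}a_mb_nS(m,n;c)\Big|^2\leq(c+M)(c+N)\sum_m|a_m|^2\sum_n|b_n|^2.
\]
So the modulus $c$ contributes $\ll q^\eps c^{-2}\sqrt{MN(c+M)(c+N)}$. Summing over multiples of $q$ gives the claim.
\end{proof}

\subsection{Removing the harmonic weights}
As in~\cite{KM}, we approximate $L(1,\mathrm{Sym}^2f)$ by a short sum. Since it is applied only to bounded functions, a sum of fixed length is enough.

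\begin{proof}[Proof of Lemma~\ref{le:weights}]
By the Rankin--Selberg formula for $\langle f,f\rangle$ and $|\HH|\sim q/12$, we have $r_f=(1+o(1))L(1,\mathrm{Sym}^2f)/\zeta(2)$ uniformly in $f$. It is known that $\Eh L(1,\mathrm{Sym}^2f)^2\to\zeta(2)^3$, which is the second moment of the corresponding Sato--Tate Euler product (see~\cite{Royer, CogMi}). Thus $\Eh r_f^2\to\zeta(2)$. For fixed $n$, the Eichler--Selberg trace formula (see~\cite{Serre}) gives
\[
\Eh r_f\lambda(n^2)=\frac{1}{|\HH|}\sum_{f\in\HH}\lambda_f(n^2)\to\frac1n.
\]
Therefore $W_0=\sum_{n\leq n_0}\lambda(n^2)/n$ satisfies $\Eh(r_f-W_0)^2\to\sum_{n>n_0}n^{-2}$. We choose $n_0$ so that this limit is below $\eta^2/4$. As $r_f>0$, we have $|r_f-(W_0)_+|\leq|r_f-W_0|$. By the Weierstrass approximation theorem there is a polynomial $W$ in the $\lambda(p)$, $p\leq n_0$, such that $0\leq W-(W_0)_+\leq\eta/2$ whenever all these variables lie in $[-2,2]$. This $W$ has the required properties.
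\end{proof}

\subsection{Euler products}
Consider the formal series
\begin{align*}
\sL(\alpha)&=\sum_n\frac{\lambda(n)}{n^{1/2+\alpha}}=\prod_p\sL_p(\alpha),&\sL_p(\alpha)&=\Big(1-\frac{\lambda(p)}{p^{1/2+\alpha}}+\frac1{p^{1+2\alpha}}\Big)^{-1},\\
\sM(u)&=\sum_m\frac{\mu(m)\lambda(m)}{\psi(m)m^{1/2+u}}=\prod_p\sM_p(u),&\sM_p(u)&=1-\frac{\lambda(p)}{\psi(p)p^{1/2+u}}.
\end{align*}
Taking expectations term by term, define
\[
F_1(\alpha,u)=\EST W\sL(\alpha)\sM(u),\qquad F_2(\alpha,\alpha',u,u')=\EST W\sL(\alpha)\sL(\alpha')\sM(u)\sM(u').
\]
The first series converges absolutely for $\re(\alpha+u)>0$, and the second when all four real parts are positive.

\begin{lemma}\label{le:Euler}
We have
\[
F_1=\frac{H_1(\alpha,u)}{\zeta(1+\alpha+u)},\qquad F_2=\frac{\zeta(1+\alpha+\alpha')\zeta(1+u+u')H_2(\alpha,\alpha',u,u')}{\zeta(1+\alpha+u)\zeta(1+\alpha+u')\zeta(1+\alpha'+u)\zeta(1+\alpha'+u')}.
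\]
The functions $H_1,H_2$ are holomorphic and bounded when all real parts are at least $-1/10$. Their values at the origin are $\zeta(2)\overline W$ and $\zeta(2)^2\overline W$, and $H_2$ is symmetric in $\alpha,\alpha'$.
\end{lemma}

\begin{proof}
By independence, $F_i$ is the product of one factor for the primes occurring in $W$ and a local expectation for every other prime. Expand the latter to second order, using $\EST\lambda(p)=\EST\lambda(p^2)=0$ and $\EST\lambda(p)^2=1$. It agrees with the Euler factor of the displayed zeta functions up to $O(p^{-6/5})$, which proves holomorphy and boundedness. At the origin, $\sL_p(0)\sM_p(0)=1/\psi(p)$ does not depend on $\lambda(p)$. So the value of $H_i$ there is
\[
\overline W\prod_p\big(\psi(p)(1-1/p)\big)^{-i}=\zeta(2)^i\,\overline W.\qedhere
\]
\end{proof}

Extend an admissible $P$ to a smooth compactly supported function on $\mathbb{R}$, and let $\widetilde P(y)=\int P(a)e^{ya}\,da$. This decays rapidly on vertical lines, and
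\begin{equation}\label{eq:Fourier}
P(a)=\frac1{2\pi i}\int_{(2)}\widetilde P(y)e^{-ya}\,dy,\qquad M_P=\frac{\LL}{\zeta(2)}\cdot\frac1{2\pi i}\int_{(2)}\widetilde P(y)\sM(y/\LL)\,dy,
\end{equation}
the second identity holding coefficient by coefficient. Put
\[
\mathfrak m(x,y)=(x+y)e^x,\qquad\mathfrak c(x,y;a,z)=(y^2-x^2)e^{xz-ya}.
\]
Then the operation
\begin{equation}\label{eq:operation}
F\longmapsto\frac{\partial^k}{\partial x^k}\Big|_{x=0}\ \frac1{2\pi i}\int_{(2)}\widetilde P(y)F(x,y)\,dy
\end{equation}
takes $\mathfrak m$ to $m_{k,P}$ and $\mathfrak c$ to $c_{k,P}$. We shall also use the bound $1/\zeta(1+s)\ll|s|$, valid for $\re(s)>0$.

\subsection{Dirichlet polynomials and Dirichlet $L$-functions}
In this subsection all moduli, lengths and heights are $q^{O(1)}$, and a star restricts a sum to primitive characters.

\begin{lemma}\label{le:mean}
Let $R,T,X\geq1$ and $|t_0|\leq T$. Let $A(\chi,t)=\sum_{n\leq X}a(n)\chi(n)n^{-1/2+it}$ with $a(n)\ll q^\eps$. Then
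\begin{align*}
\sum_{r\leq R}\ \sumstar_{\chi\bmod r}\int_{-T}^T|A(\chi,t)|^2\,dt&\ll q^\eps(R^2T+X),\\
\sum_{r\leq R}\ \sumstar_{\chi\bmod r}\int_{-T}^T|L(\tfrac12-it+it_0,\chi)A(\chi,t)|^2\,dt&\ll q^\eps\big(R^2T+(RT)^{1/2}X\big).
\end{align*}
\end{lemma}

\begin{proof}
The first bound is the hybrid large sieve~\cite[Theorem 7.1]{Montgomery}. For the second, truncate both sums of the approximate functional equation~\cite[Theorem 5.3]{IK} at $N_0=q^\eps(RT)^{1/2}$, and then write their weights as Mellin integrals. For $|t|\leq2T$ this gives
\[
L(\tfrac12-it,\chi)\ll 1+q^\eps\int_{-q^\eps}^{q^\eps}\Big|\sum_{n\leq N_0}\chi(n)n^{-1/2-\eps+it+it'}\Big|\,dt'.
\]
We now apply the first bound to the product of this sum and $A(\chi,t)$.
\end{proof}

Let $N(\sigma,T,\chi)$ be the number of zeroes of $L(s,\chi)$ with $\re(s)\geq\sigma$ and $|\im(s)|\leq T$. Montgomery's density theorem~\cite[Theorem 12.2]{Montgomery} implies that, for $R\geq1$, $T\geq2$ and $1/2\leq\sigma\leq1$,
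\begin{equation}\label{eq:density}
\sum_{r\leq R}\ \sumstar_{\chi\bmod r}N(\sigma,T,\chi)\ll(R^2T)^{5(1-\sigma)/2}(\log RT)^{14}.
\end{equation}

Let $\phi$ be a smooth function supported in $[1/2,2]$ with $\phi^{(j)}\ll_j1$, let $X\gg1$, and let $e\leq q^{O(1)}$ be a positive integer. We call
\[
\sum_{(m,e)=1}\frac{\mu(m)\chi(m)}{\psi(m)m^{1/2-it}}\phi\Big(\frac mX\Big)\qquad\text{and}\qquad\sum_{p\nmid e}\frac{\chi(p)\log p}{p^{1/2-it}}\phi\Big(\frac pX\Big)
\]
a \emph{M\"obius sum} and a \emph{prime sum} of length $X$. For primitive $\chi$, call $(\chi,t)$ \emph{polar} if $\chi$ has conductor $1$ and $|t|\leq5q^\eps$, and in this case put $\beta(\chi,t)=\Theta$. Otherwise let $\beta(\chi,t)$ be the least $\beta\geq1/2$ such that $L(s,\chi)\neq0$ in the region $\re(s)>\beta$, $|\im(s)+t|\leq4q^\eps$. By~\eqref{eq:QRH} we always have $\beta(\chi,t)\leq\Theta$.

\begin{lemma}\label{le:pointwise}
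Let $\beta=\beta(\chi,t)$. Then $L(\beta+\eps-it+it_0,\chi)\ll q^\eps$ for $|t_0|\leq q^\eps$, and every M\"obius sum of length $X$ is $\ll q^\eps X^{\beta-1/2}$. Unless $(\chi,t)$ is polar, the same bound holds for every prime sum of length $X$.
\end{lemma}

\begin{proof}
Suppose first that $(\chi,t)$ is not polar. We use Littlewood's argument with the Borel--Carath\'eodory and three circles theorems~\cite[Theorem 14.2]{Titchmarsh}, applied to discs of bounded radius. It gives $\log L(s,\chi)=o(\log q)$ for $\re(s)\geq\beta+\eps/2$ and $|\im(s)+t|\leq2q^\eps$. Hence $L$, $1/L$ and $L'/L$ are $\ll q^\eps$ for $\re(s)\geq\beta+\eps$ and $|\im(s)+t|\leq q^\eps$. In the polar case the bounds for $\zeta$ on the line $\re(s)=\Theta+\eps$, and for $1/\zeta$ on and to the right of it, follow in the same way from~\eqref{eq:QRH}.

The generating series of a M\"obius sum is $1/L(s,\chi)$ times an Euler product that is $\ll q^\eps$ for $\re(s)\geq1/2$. That of a prime sum differs from $-L'/L(s,\chi)$ by a holomorphic function that is $\ll q^\eps$ for $\re(s)\geq1/2+\eps$. The claims follow on applying Mellin inversion, truncating at $|\im(s)+t|=q^\eps$ and moving the contour to $\re(s)=\beta+\eps$.
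\end{proof}

\section{Proof of Propositions~\ref{prop:Y} and~\ref{prop:second}}\label{sec:routine}

Fix $\theta\in(4/5,1)$ such that $h$ and all the admissible functions in question vanish on $[\theta,\infty)$, and put $\delta=(1-\theta)/2$. Then $Y$, $M_P$, $WY$ and $WM_P$ are polynomials of length $O(q^{1/2-\delta})$. We take $\eps$ small in terms of $\delta$ and $1-\Theta$. All primes occurring in $Y$ exceed a fixed power of $q$, so for large $q$ they do not occur in $W$.

\begin{proof}[Proof of Proposition~\ref{prop:Y}]
For $j\leq4$, the function $WY^j$ is a product of two polynomials of length $O(q^{1-2\delta})$. Lemma~\ref{le:LS} gives $\Eh WY^j=\overline W\,\EST Y^j+o(1)$. Under $\EST$, the variable $Y$ is a sum of independent symmetric terms that are uniformly $o(1)$, and its variance tends to $v$ by Mertens' theorem. This gives the first claim. The second follows from~\eqref{eq:rootbound}.
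\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:second}]
Let $\alpha=x/\LL$ and $\alpha'=x'/\LL$, where $|x|=1$ and $|x'|=1/2$. By the functional equation,
\[
\Lambda(\alpha)\Lambda(\alpha')=I(\alpha,\alpha')+I(-\alpha,-\alpha'),\qquad I(\alpha,\alpha')=\frac1{2\pi i}\int_{(2)}\Lambda(\alpha+s)\Lambda(\alpha'+s)\frac{ds}s.
\]
Expand $I$ as a series in $\lambda(n)\lambda(n')$. The terms with $nn'>q^{1+\eps}$ are negligible. The remaining terms with $q\mid nn'$ contribute $O(q^{-1+\eps})$ to $I$, while trivially $WM_PM_Q\ll q^{1/2}$. These terms also contribute nothing to the Sato--Tate average. What is left of $I$ is a polynomial of length $q^{1+\eps}$, and $WM_PM_Q$ has length $O(q^{1-2\delta})$. By Lemma~\ref{le:LS} and~\eqref{eq:Fourier}, the average $\Eh WI(\alpha,\alpha')M_PM_Q$ therefore equals $o(1)$ plus
\begin{multline*}
\frac{\LL^2}{\zeta(2)^2(2\pi i)^3}\int_{(2)}\int_{(2)}\int_{(2)}\widetilde P(y)\widetilde Q(y')\,\qh^{\,\alpha+\alpha'+2s}\Gamma(1+\alpha+s)\Gamma(1+\alpha'+s)\\
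\cdot F_2\Big(\alpha+s,\alpha'+s,\frac y\LL,\frac{y'}\LL\Big)\frac{ds}{s}\,dy\,dy'.
\end{multline*}

We move the $s$-contour to $\re(s)=-\min(\frac1{20},\frac{1-\Theta}2)$. By~\eqref{eq:QRH} and Lemma~\ref{le:Euler}, the new integral is $o(1)$, and the only poles crossed are $s=0$ and $s=-(\alpha+\alpha')/2$. The residue at the second pole cancels the corresponding residue from $I(-\alpha,-\alpha')$, because $H_2$ is symmetric.

At $s=0$, the quantity $\LL^2F_2/\zeta(2)^2$ is $\ll(|y|+|y'|)^4$ and tends to $\overline W$ times
\[
\frac{(x+y)(x+y')(x'+y)(x'+y')}{(x+x')(y+y')}=(x+y)(x'+y')+\frac{(y^2-x^2)(y'^2-x'^2)}{(x+x')(y+y')}.
\]
We multiply this by $\qh^{\,\alpha+\alpha'}=e^{x+x'}$ and add the same expression with $(x,x')$ replaced by $(-x,-x')$. The result is
\[
\mathfrak m(x,y)\mathfrak m(x',y')+\mathfrak m(-x,y)\mathfrak m(-x',y')+\int_0^\infty\!\!\int_{-1}^1\mathfrak c(x,y;a,z)\mathfrak c(x',y';a,z)\,dz\,da.
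\]
By Cauchy's formula and dominated convergence, we may apply~\eqref{eq:operation} in both pairs of variables. This gives the proposition.
\end{proof}

\section{Proof of Proposition~\ref{prop:long}}\label{sec:long}

We keep $\delta$ from Section~\ref{sec:routine}. Let $j\in\{0,1,2\}$ and $\alpha=x/\LL$ with $|x|=1$, and write
\[
G:=WM_PY^j=\sum_\ell\frac{g(\ell)\lambda(\ell)}{\sqrt\ell}.
\]
This is a polynomial of length $O(q^{3/2-3\delta})$. Splitting Hecke's integral for $\Lambda(\alpha)$ at the fixed point of the Fricke involution gives
\[
\Lambda(\alpha)=D_\alpha+w_fD_{-\alpha},\qquad D_\alpha=\sum_n\frac{\lambda(n)}{\sqrt n}V_\alpha\Big(\frac n\qh\Big),\qquad V_\alpha(y)=y\int_1^\infty e^{-yu}u^\alpha\,du.
\]
For $y\geq q^{-O(1)}$ and fixed $i\geq 0$ we have $y^iV_\alpha^{(i)}(y)\ll(1+y)^{-E}$.

When $j=2$, we group $D_\alpha G$ as $(D_\alpha Y)(WM_PY)$. Up to a negligible error, both factors have length at most $q^{1-\delta+\eps}$. The cases $j<2$ are similar, so Lemma~\ref{le:LS} gives
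\begin{equation}\label{eq:firsthalf}
\Eh D_\alpha G=\sum_\ell\frac{g(\ell)}{\ell}V_\alpha\Big(\frac\ell\qh\Big)+O(q^{-\delta}).
\end{equation}

For the other half we use~\eqref{eq:rootPet}. Its main term comes from replacing the sum over $n$ by an integral when $b=1$. Accordingly we define $\mathcal{R}(\ell)$ by
\begin{equation}\label{eq:Rdef}
\Eh w_fD_{-\alpha}\lambda(\ell)=\frac1\qh\int_0^\infty V_{-\alpha}\Big(\frac y\qh\Big)J_1\Big(\frac{2\sqrt{\ell y}}{\qh}\Big)\frac{dy}{\sqrt y}+\mathcal{R}(\ell).
\end{equation}
For $a,b>0$, the power series of $J_1$ gives $\int_0^\infty\sqrt y\,J_1(2\sqrt{ay})e^{-by}\,dy=\sqrt a\,b^{-2}e^{-a/b}$. Hence the first term on the right of~\eqref{eq:Rdef} is
\[
\frac{\sqrt\ell}{\qh}\int_1^\infty e^{-\ell/(\qh u)}u^{-2-\alpha}\,du=\frac{\sqrt\ell}{\qh}\int_0^1e^{-\ell u/\qh}u^\alpha\,du=\frac1{\sqrt\ell}\Big(\Gamma(1+\alpha)\Big(\frac\qh\ell\Big)^\alpha-V_\alpha\Big(\frac\ell\qh\Big)\Big).
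\]
Combining this with~\eqref{eq:firsthalf}, we obtain
\begin{equation}\label{eq:split}
\Eh\Lambda(\alpha)G=\Gamma(1+\alpha)e^x\,\EST G\sL(\alpha)+\mathcal{E}+O(q^{-\delta}),\qquad\mathcal{E}:=\sum_\ell\frac{g(\ell)\mathcal{R}(\ell)}{\sqrt\ell}.
\end{equation}
We show in Section~\ref{ssec:error} that $\mathcal{E}\ll q^{-\delta'}$ for some $\delta'>0$.

\subsection{Main terms}
We insert~\eqref{eq:Fourier} and put $u=y/\LL$, where $\re(y)=2$. For a prime $p$ occurring in $Y$ we have, uniformly in $y$,
\begin{align*}
\EST\sL_p(\alpha)\sM_p(u)&=1+O(p^{-1}),\\
\EST\lambda(p)\sL_p(\alpha)\sM_p(u)&=p^{-1/2}(p^{-\alpha}-p^{-u})+O(p^{-1}),\\
\EST\lambda(p)^2\sL_p(\alpha)\sM_p(u)&=1+O(p^{-1/2}).
\end{align*}
Therefore $\EST WY^j\sL(\alpha)\sM(u)=F_1(\alpha,u)\Pi_j$, where $\Pi_j$ is bounded and, by Mertens' theorem,
\[
\Pi_0=1,\qquad\Pi_1\to\Pi:=\int_0^1h(s)(e^{-xs}-e^{-ys})\,ds,\qquad\Pi_2\to v+\Pi^2.
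\]
By Lemma~\ref{le:Euler}, the quantity $e^x\LL F_1(\alpha,u)/\zeta(2)$ is $\ll|y|$ and tends to $\overline W\mathfrak m(x,y)$.

To rewrite the limits, we use the identities
\begin{align*}
e^{-xs}-e^{-ys}&=(y-x)\int_0^se^{-ya-x(s-a)}\,da,\\
(e^{-xs}-e^{-ys})(e^{-xt}-e^{-yt})&=(y-x)\int_0^{s+t}e^{-ya-x(s+t-a)}(\mathbf{1}_{a<s}-\mathbf{1}_{a>t})\,da.
\end{align*}
In the first we substitute $1-z=s-a$. In the second we substitute $1-z=s+t-a$, so that the last bracket becomes $\mathbf{1}_{s>a}-\mathbf{1}_{s>1-z}$. For $i=1,2$ we get
\[
\mathfrak m(x,y)\Pi^i=\int_0^\infty\!\!\int_{-1}^1\mathfrak c(x,y;a,z)K_i(a,z)\,dz\,da.
\]
Given the bound for $\mathcal{E}$, all three parts of Proposition~\ref{prop:long} now follow from~\eqref{eq:split} by Cauchy's formula, dominated convergence and~\eqref{eq:operation}.

\subsection{Error terms}\label{ssec:error}
Let $1=\sum_N\phi(y/N)$ be a smooth partition of unity on $(0,\infty)$, where $N$ runs over the integral powers of $2$ and $\phi$ is supported in $[1/2,2]$. Put $\Phi_N(y)=y^{-1/2}V_{-\alpha}(y/\qh)\phi(y/N)$. By~\eqref{eq:rootPet} and~\eqref{eq:Rdef},
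\begin{multline*}
\mathcal{R}(\ell)=\frac1\qh\sum_N\sum_{(b,q)=1}\frac1b\bigg(\sum_nS(\ell\overline q,n;b)\Phi_N(n)J_1\Big(\frac{2\sqrt{\ell n}}{\qh\,b}\Big)\\
-\mathbf{1}_{b=1}\int_0^\infty\Phi_N(y)J_1\Big(\frac{2\sqrt{\ell y}}{\qh}\Big)dy\bigg).
\end{multline*}
By Weil's bound, the bound $J_1(y)\ll y$ and the decay of $V_{-\alpha}$, we may restrict to $q^{-10}\leq N\leq q^{1/2+\eps}$ and $b\leq q^{20}$. It then suffices to treat one value of $N$ and dyadic ranges $b\asymp b_0$, $\ell\asymp L$. Write
\[
B=\sqrt{NL/q},\qquad X=B/b_0.
\]

The argument of the Bessel function is $\asymp X$. For $y\asymp X$ we have
\[
J_1(y)=\int_{\mathbb{R}}\mathcal{J}(t)y^{2it}\,dt,\qquad\mathcal{J}(t)\ll\min(X,X^{-1})\Big(1+\frac{|t|}{1+X}\Big)^{-E}.
\]
To see this, apply Mellin inversion to $J_1$ times a smooth cut-off. For $X\leq1$ the bound follows by partial integration. For $X>1$, write $J_1(y)=y^{-1/2}\re(e^{iy}\omega(y))$ with $y^k\omega^{(k)}(y)\ll_k1$. Then use the second derivative test if $|t|\asymp X$, and partial integration otherwise.

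The Mellin transform of $\Phi_N$ satisfies $\widetilde\Phi_N(s)\ll N^{\re(s)-1/2}(1+|s|)^{-E}$. Let
\[
\mathcal{D}(s;\ell,b)=\sum_{n\geq1}S(\ell\overline q,n;b)n^{-s}.
\]
This function is entire for $b>1$. For $b=1$ it equals $\zeta(s)$, and its pole produces the integral subtracted above. So the part of $\mathcal{R}(\ell)$ under consideration equals, for any $\sigma<1$,
\begin{equation}\label{eq:piece}
\frac1\qh\sum_{\substack{b\asymp b_0\\(b,q)=1}}\frac1b\int_{\mathbb{R}}\mathcal{J}(t)\Big(\frac{4\ell}{\qh^{\,2}b^2}\Big)^{it}\frac1{2\pi i}\int_{(\sigma)}\widetilde\Phi_N(s+it)\mathcal{D}(s;\ell,b)\,ds\,dt.
\end{equation}
Opening the Kloosterman sum and applying Hurwitz's functional equation gives
\begin{equation}\label{eq:Hurwitz}
\mathcal{D}(s;\ell,b)=\Gamma(1-s)\sum_{\substack{n\neq0\\(n,b)=1}}\exp\Big(\frac{2\pi i\,\ell\,\overline{qn}}{b}\Big)\Big(-\frac{2\pi in}b\Big)^{s-1}\qquad(\re(s)<0).
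\end{equation}

\subsubsection*{Short twists}
On the line $\sigma=-\eps$, formula~\eqref{eq:Hurwitz} gives $\mathcal{D}\ll b^{1+\eps}(1+|s|)^{1/2+\eps}$. Thus~\eqref{eq:piece} is
\[
\ll q^{-1/2+\eps}\min(X,X^{-1})(1+X)^{3/2}b_0N^{-1/2}\ll q^{-1/2+\eps}BN^{-1/2}.
\]
This recovers the known bound $\mathcal{R}(\ell)\ll\sqrt\ell\,q^{-1+\eps}$. It follows that any polynomial of length $O(q^{1-2\delta})$ contributes $O(q^{-\delta})$ to $\mathcal{E}$. In particular the cases $j=0,1$ are complete.

Now let $j=2$. In $WM_P$ we factor out of the mollifier variable the primes that occur in $W$. This expresses $G$ through products $\lambda(\ell_0m)\lambda(p)\lambda(p')$, where $\ell_0\ll1$ and $m$ is free of those primes. Such a product equals $\lambda(\ell_0mpp')$ plus $O(1)$ terms $\lambda(\ell_0mpp'/d^2)$ with $1<d\mid pp'$. The latter terms form a polynomial of length $O(q^{1-2\delta})$ and can be discarded. After smooth dyadic partitions, it remains to bound the sum of~\eqref{eq:piece} against $a(\ell)/\sqrt\ell$, where
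\[
a(\ell)=\sum_{\substack{\ell=\ell_0mpp'\\(m,e_0)=1}}\frac{\mu(m)}{\psi(m)}\phi_1\Big(\frac m{X_1}\Big)\phi_2\Big(\frac p{X_2}\Big)\phi_3\Big(\frac{p'}{X_3}\Big)\log p\log p'.
\]
Here $\ell_0,e_0\ll1$, the $\phi_i$ are supported in $[1/2,2]$ and have bounded derivatives, and
\begin{equation}\label{eq:ranges}
X_1,X_2,X_3\ll q^{1/2-\delta},\qquad L=X_1X_2X_3,\qquad N\leq q^{1/2+\eps}.
\end{equation}

\subsubsection*{Passing to characters}
In~\eqref{eq:Hurwitz} we cancel $d=(\ell,b)$ from the fraction and expand the exponential in characters modulo $b/d$. The condition $(\ell/d,b/d)=1$ is then enforced by the characters, and we get
\[
\mathcal{D}(s;\ell,b)=\sum_{d\mid(\ell,b)}\ \sum_{\chi'\bmod b/d}\chi'(\ell/d)\,\mathcal{K}(s;\chi',d),
\]
where
\[
\mathcal{K}(s;\chi',d)=\Gamma(1-s)\frac{\tau(\overline{\chi'})}{\varphi(b/d)}\sum_{\substack{n\neq0\\(n,b)=1}}\overline{\chi'}(qn)\Big(-\frac{2\pi in}b\Big)^{s-1}.
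\]
Let $\chi'$ be induced by the primitive character $\chi$ modulo $r$, and write $b=der$. The sum over $n$ is continued analytically by $L(1-s,\overline\chi)$, with the Euler factors at the primes dividing $de$ removed. So $\mathcal{K}$ is holomorphic for $0<\re(s)<1$. We have $|\tau(\overline{\chi'})|\leq\sqrt r$. Stirling's formula and the functional equation of $L(s,\chi)$ thus give, for $1/2\leq\sigma=\re(s)\leq\Theta+\eps$,
\begin{equation}\label{eq:K}
\mathcal{K}\ll q^\eps(1+|s|)^{1/2-\sigma}\,\frac{b^{1-\sigma}\sqrt r}{er}\,|L(1-s,\overline\chi)|\ll q^\eps d^{1-\sigma}e^{-\sigma}|L(s,\chi)|.
\end{equation}

Up to a factor of modulus $d^{-1/2}$, the sum over $\ell$ has become
\begin{equation}\label{eq:ellsum}
\sum_{\substack{d\mid\ell\\(\ell/d,e)=1}}a(\ell)\chi(\ell/d)(\ell/d)^{-1/2+it}.
\end{equation}
We sort its terms according to the values of
\[
d_0=(d,\ell_0),\quad d_1=(d/d_0,m),\quad d_2=(d/(d_0d_1),p),\quad d_3=d/(d_0d_1d_2).
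\]
The condition $d\mid\ell$ is equivalent to $d_3\mid p'$, and for fixed $d_i$ the three variables separate. So~\eqref{eq:ellsum} is a sum of $O(q^\eps)$ products $A_1A_2A_3$ with coefficients $O(q^\eps)$. Here $A_i$ has length $X_i'=X_i/d_i\gg1$, and
\begin{equation}\label{eq:lengths}
X_1'X_2'X_3'\asymp L/d.
\end{equation}
The factor $A_1$ is a M\"obius sum. For $i=2,3$, the factor $A_i$ is a prime sum if $d_i=1$. Otherwise $A_i=1$ and $X_i'\asymp1$. The coefficients of the $A_i$ do not depend on $r$, $\chi$ or $t$.

Put
\[
H=\frac{B}{de},\qquad Z=\max(1,X^{-1}),\qquad T=q^\eps(1+X).
\]
The conductor satisfies $r\leq R$ for some $R\asymp b_0/(de)$. If the sum over $r$ is not empty, then
\[
HZ\gg1,\qquad RT\ll q^\eps HZ,\qquad R^2T\ll q^\eps H^2Z^2.
\]
Moreover $\mathcal{J}(t)/(\qh\,b)\ll Z^{-2}(NL)^{-1/2}$. Writing $s=\sigma-it+it_0$, we may restrict to $|t|\leq T$ and $|t_0|\leq q^\eps$. By~\eqref{eq:K}, our sum is at most $q^\eps$ times the sum over $d,e\leq q^{20}$ of expressions
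\begin{multline*}
\Sigma(d,e)=\frac{1}{Z^2\sqrt{NL}}\sum_{r\leq R}\ \sumstar_{\chi\bmod r}\int_{-T}^T\int_{-q^\eps}^{q^\eps}\Big(\frac Nd\Big)^{\sigma-1/2}e^{-\sigma}\\
\cdot|L(\sigma-it+it_0,\chi)A_1A_2A_3|\,dt_0\,dt,
\end{multline*}
apart from a negligible error. Since the contour can be moved before taking absolute values, we are free to choose $\sigma\in[1/2,\Theta+\eps]$ depending on $d,e,\chi$ and $t$. We claim that
\begin{equation}\label{eq:goal}
\Sigma(d,e)\ll\frac{q^{\eps}}{de}\big(q^{-\delta/4}+q^{-2\delta(1-\Theta)}\big).
\end{equation}
Summing this over $d$ and $e$ gives the required bound for $\mathcal{E}$. There are two cases.

\medskip
\textbf{Case 1: $N^2\geq Bde\,q^\delta$.}
We take $\sigma=1/2$. Apply the Cauchy--Schwarz inequality to the factors $L(1/2-it+it_0,\chi)A_1$ and $A_2A_3$, and then Lemma~\ref{le:mean}. The powers of $Z$ are absorbed by $Z^{-2}$, and we obtain
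\[
\Sigma(d,e)\ll\frac{q^\eps}{\sqrt{eNL}}\big(H^2+H^{1/2}X_1'\big)^{1/2}\big(H^2+X_2'X_3'\big)^{1/2}.
\]
By~\eqref{eq:lengths} we have $H^2\ll NX_1'X_2'X_3'/(qde)$. So~\eqref{eq:ranges} gives
\[
H^2\ll X_2'X_3'\qquad\text{and}\qquad H^2\ll q^{-2\delta}\frac{NX_1'}{de}.
\]
The assumption of this case says that $H^{1/2}\leq q^{-\delta/2}N/(de)$. Hence
\[
\Sigma(d,e)\ll\frac{q^\eps}{\sqrt{eNL}}\Big(q^{-\delta/2}\frac{N}{de}\cdot\frac Ld\Big)^{1/2}=\frac{q^{\eps-\delta/4}}{de}.
\]

\medskip
\textbf{Case 2: $N^2<Bde\,q^\delta$.}
Since $B^2=NL/q$, we now have $N^3<(L/q)(de)^2q^{2\delta}$. By~\eqref{eq:ranges} we have $L/q\ll q^{1/2-3\delta}$, and therefore
\begin{equation}\label{eq:Hsmall}
H^3=\frac{(NL/q)^{3/2}}{(de)^3}\leq(L/q)^2q^{\delta}\ll q^{1-5\delta}.
\end{equation}
We take $\sigma=\beta+\eps$ with $\beta=\beta(\chi,t)$.

Suppose first that $(\chi,t)$ is not polar. By Lemma~\ref{le:pointwise} and~\eqref{eq:lengths}, the integrand divided by $\sqrt{NL}$ is
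\begin{equation}\label{eq:integrand}
\ll q^\eps(NL)^{\beta-1}d^{1-2\beta}e^{-\beta}\leq q^\eps(NL)^{\beta-1}(de)^{1-2\beta}=\frac{q^\eps}{de}(qH^2)^{\beta-1}.
\end{equation}
We split $[1/2,\Theta]$ into intervals of length at most $1/\LL$. By~\eqref{eq:density} and the trivial bound, the non-polar pairs $(\chi,t)$ with $\beta(\chi,t)\geq\beta$ have total measure
\[
\ll q^\eps(H^2Z^2)^{\rho},\qquad\rho=\min\big(1,\tfrac52(1-\beta)\big).
\]
Since $\rho\leq1$, the power of $Z$ is again absorbed by $Z^{-2}$. Also $0\leq2\rho-2(1-\beta)\leq3(1-\beta)$. By~\eqref{eq:Hsmall}, the non-polar pairs therefore contribute
\[
\ll\frac{q^\eps}{de}\max_{1/2\leq\beta\leq\Theta}H^{2\rho}(qH^2)^{\beta-1}\ll\frac{q^\eps}{de}\max_{1/2\leq\beta\leq\Theta}\Big(\frac{1+H^3}{q}\Big)^{1-\beta}\ll\frac{q^{\eps-5\delta(1-\Theta)}}{de}.
\]

The polar pairs have measure $O(q^\eps)$ and $\beta=\Theta$. For them we bound $A_2A_3$ trivially, which multiplies~\eqref{eq:integrand} by $(X_2'X_3')^{1-\Theta}$. Since $HZ\gg1$ and $Z\geq1$, we have $Z^{-2}H^{2\Theta-2}\ll1$. So the polar pairs contribute
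\[
\ll\frac{q^\eps}{de}\Big(\frac{X_2'X_3'}{q}\Big)^{1-\Theta}\ll\frac{q^{\eps-2\delta(1-\Theta)}}{de}.
\]
This proves~\eqref{eq:goal}, and completes the proofs of Proposition~\ref{prop:long} and Theorem~\ref{thm:main}. \qed

\begin{thebibliography}{99}

\bibitem{Bettin}
S.~Bettin. The first moment of twisted Hecke $L$-functions with unbounded shifts. \emph{Funct. Approx. Comment. Math.}, 56, 2017.

\bibitem{Brumer}
A.~Brumer. The rank of $J_0(N)$. \emph{Ast\'erisque}, 228:41--68, 1995.

\bibitem{CM}
M.~\v Cech and K.~Matom\"aki. On optimality of mollifiers. Pre-print, arXiv, 2025.

\bibitem{CogMi}
J.~Cogdell and P.~Michel. On the complex moments of symmetric power $L$-functions at $s=1$. \emph{Int. Math. Res. Not.}, (31):1561--1617, 2004.

\bibitem{Duke}
W.~Duke. The critical order of vanishing of automorphic $L$-functions with large level. \emph{Invent. Math.}, 119:165--174, 1995.

\bibitem{DFI}
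W.~Duke, J.~B. Friedlander, and H.~Iwaniec. Bounds for automorphic $L$-functions. II. \emph{Invent. Math.}, 115:219--239, 1994.

\bibitem{GZ}
B.~H. Gross and D.~B. Zagier. Heegner points and derivatives of $L$-series. \emph{Invent. Math.}, 84:225--320, 1986.

\bibitem{IK}
H.~Iwaniec and E.~Kowalski. \emph{Analytic number theory}. Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{ILS}
H.~Iwaniec, W.~Luo, and P.~Sarnak. Low lying zeros of families of $L$-functions. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 91:55--131, 2000.

\bibitem{IS}
H.~Iwaniec and P.~Sarnak. The non-vanishing of central values of automorphic $L$-functions and Landau--Siegel zeros. \emph{Israel J. Math.}, 120:155--177, 2000.

\bibitem{KM}
E.~Kowalski and P.~Michel. A lower bound for the rank of $J_0(q)$. \emph{Acta Arith.}, 94:303--343, 2000.

\bibitem{KMV}
E.~Kowalski, P.~Michel, and J.~VanderKam. Non-vanishing of high derivatives of automorphic $L$-functions at the center of the critical strip. \emph{J. Reine Angew. Math.}, 526:1--34, 2000.

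\bibitem{Montgomery}
H.~L. Montgomery. \emph{Topics in multiplicative number theory}. Lecture Notes in Math. 227, Springer, 1971.

\bibitem{Murty}
M.~R. Murty. The analytic rank of $J_0(N)(\mathbb{Q})$. In \emph{Number theory (Halifax, 1994)}, CMS Conf. Proc. 15, pages 263--277, 1995.

\bibitem{OpenAI}
OpenAI. The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$. Pre-print, 30 September 2026, \texttt{github.com/openai/math}.

\bibitem{Royer}
E.~Royer. Statistique de la variable al\'eatoire $L(\mathrm{sym}^2f,1)$. \emph{Math. Ann.}, 321:667--687, 2001.

\bibitem{Serre}
J.-P. Serre. R\'epartition asymptotique des valeurs propres de l'op\'erateur de Hecke $T_p$. \emph{J. Amer. Math. Soc.}, 10:75--102, 1997.

\bibitem{Sound}
K.~Soundararajan. Nonvanishing of quadratic Dirichlet $L$-functions at $s=\frac12$. \emph{Ann. of Math. (2)}, 152:447--488, 2000.

\bibitem{Titchmarsh}
E.~C. Titchmarsh. \emph{The theory of the Riemann zeta-function}. Second edition, Oxford University Press, 1986.

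\bibitem{VanderKam}
J.~M. VanderKam. The rank of quotients of $J_0(N)$. \emph{Duke Math. J.}, 97:545--577, 1999.

\bibitem{Xu}
Y.~Xu. Simple zeros of the Riemann zeta-function: a local multiplicity test and long mixed moments. Pre-print, arXiv:2611.34546, 2026.

\end{thebibliography}

\end{document}
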